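\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\def\reals{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\cal E}}
\def\T{{\cal T}}
\def\eps{{\varepsilon}}

\begin{document}

\title{Convex polygons have many distinct distances\\ at an average vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be the vertex set of a convex $n$-gon, and let $d(x)$ be the number of distinct
distances from $x\in P$ to the other vertices. We prove that $\sum_x d(x)\ge\binom n2$ for all
sufficiently large $n$, as conjectured by Fishburn, and that exactly one $n$-gon, up to
similarity, attains this bound. We also describe the polygons for which the sum is
$(1/2+o(1))n^2$.
\end{abstract}

\section*{The problem and its background}

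Given a set $P$ of $n$ points in strictly convex position in $\reals^2$, write $d(x)$ for the
number of distinct distances from $x\in P$ to the other points of $P$, and put
$S(P)=\sum_{x\in P}d(x)$. In 1946 Erd\H os \cite{E46} conjectured that $P$ determines at least
$\lfloor n/2\rfloor$ distances, which Altman \cite{Al} proved, and further that
$d(x)\ge\lfloor n/2\rfloor$ for some $x$. Fishburn proposed the stronger inequality
\begin{equation}\label{conj}
S(P)\ge\binom n2 ;
\end{equation}
see \cite{EF,Fi} and \cite[Problem 93]{Bl}. Here one is not free to choose a convenient
vertex, and the distances from all parts of the polygon have to be controlled together.

The published bounds on $S(P)$ come from counting isosceles triangles. Szemer\'edi's argument
(see \cite{NPPZ}) gives $S(P)\ge n(n-1)/3$. Dumitrescu \cite{Du} raised the constant $1/3$ to
$13/36$, and Nivasch, Pach, Pinchasi and Zerbib \cite{NPPZ} raised it to $13/36+1/22701$. (These
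results are stated for $\max_x d(x)$, but their proofs bound the average.) An example in
\cite{NPPZ} shows that a bound on the total number of isosceles triangles cannot by itself give
a constant above $5/12$. For sets that are only assumed to have no three collinear points,
Bhowmick \cite{Bh} recently obtained $(1/3+1/200)n$ distances in total.

\section*{Our results}

We prove \eqref{conj} for large $n$ and find all cases of equality. An \emph{alternating
$2m$-gon} is a set similar to $\{\rho_ke^{\pi ik/m}\mid 0\le k<2m\}$, where $\rho_k$ alternates
between $1$ and a \emph{ratio} $r$ with $\cos(\pi/m)<r<1$.

\begin{theorem}\label{main}
Let $P$ be a set of $n$ points in convex position, with $n$ sufficiently large. Then
$S(P)\ge\binom n2$. For odd $n$, equality holds exactly for the regular $n$-gon. For $n=2m$, it
holds exactly for the alternating $n$-gon whose ratio satisfies $r=2\cos(\pi/n)-1$ if $m$ is
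odd, and $3r^2-2r\cos(\pi/m)=1$ if $m$ is even.
\end{theorem}

By averaging, this contains the single-vertex bound $\lfloor n/2\rfloor$ for large $n$. The
proof gives no explicit threshold for $n$, and leaves \eqref{conj} open below that threshold.
Its main step is a stability result.

\begin{theorem}\label{main2}
For every $\eps>0$ there is $\delta>0$ such that, for $n$ sufficiently large, every set $P$ of
$n$ points in convex position with $S(P)\le(1/2+\delta)n^2$ differs in at most $\eps n$ points
from a regular or an alternating polygon.
\end{theorem}

The proof has parallels with the work of Raz, Roche-Newton and Sharir \cite{RRS} on heavy lines. They
encode repeated distances as incidences with a multiset of curves, observe that curves of high
multiplicity force a special configuration, and restrict that configuration by an inequality
between convexity and sumsets. In our setting the curves are replaced by graphs of linear maps.
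Their multiplicities turn out to be so high that the repeated distances must come from circles
and lima\c cons. The sumset inequality of \cite{RRS} then shows that the surviving circles are
concentric, and that every stray point creates many new distances.

We borrow two further ideas. The use of blocks of consecutive points to find small dense
configurations is due to Solymosi \cite{So} (see also \cite{KPR,SZ}), and the principle that
coinciding compositions produce a group is that of Elekes and Szab\'o \cite{ES}.

\section*{Preliminary results}

We argue with sequences of sets $P$ in convex position, with $|P|\le n$ and $n\to\infty$, and
pass to subsequences freely. \emph{Bounded} means bounded independently of $n$. We identify
$\reals^2$ with $\C$ when convenient. The bisector of two points of $P$ meets the boundary of the
polygon in exactly two points. A nonzero vector is the difference of at most two ordered pairs
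of points of $P$.

\begin{theorem}[{\bf Li and Roche-Newton \cite{LR}, in the form of \cite[Theorem 4]{RRS}}]
If $f$ is a continuous, strictly convex or concave function on $\reals$, and $U,V\subset\reals$
are finite, then $|U-U|^5|f(U)+V|^6=\Omega\left(|U|^{11}|V|^3/\log^2|U|\right)$.
\end{theorem}

Only the values of $f$ on $U$ matter, so $f$ may be given on an interval. Taking $V=f(U)$ gives
the following statement, which also follows from Jarn\'ik's classical bound for lattice points
on convex arcs.

\begin{cor}\label{conv}
Let $f$ be strictly convex or concave on an interval containing $U$. If each of $U$ and $f(U)$
lies in an arithmetic progression of length $O(n)$, then $|U|=O(n^{4/5})$.
\end{cor}

\paragraph{Special curves.}
A \emph{special curve} is a circle, or a lima\c con $\{c+b\chi+a\chi^2\mid |\chi|=1\}$ with
$a,b,c\in\C$ and $ab\ne0$. A triple $(x,y,y')$ with $y\ne y'$ and $|x-y|=|x-y'|$ is
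\emph{regular} for a circle if $y,y'$ lie on it and $x$ is not its center. It is \emph{regular}
for a lima\c con if, for some $\chi,\chi'$ of modulus $1$,
$$
y=c+b\chi+a\chi^2,\qquad y'=c+b\chi'+a\chi'^2,\qquad x=c-a\chi\chi'.
$$
The map $\chi\mapsto(c+b\chi+a\chi^2,\ \bar c+\bar b/\chi+\bar a/\chi^2)$ parametrizes an
irreducible quartic, and identifies at most one pair of parameters. Two such parametrizations of
the same quartic differ by a M\"obius map that fixes $0$, $\infty$ and the unit circle, that is,
by a rotation of $\chi$. So regularity depends only on the curve, and distinct special curves
share at most $16$ points. For fixed $x$, a finite subset $A$ of a special curve contains at most
$(|A|+1)/2$ unordered pairs that form a regular triple with $x$.

These curves enter through the next lemma, which is proved in the appendix. An \emph{exponential
polynomial} on $\reals^q$ is a finite sum of terms $p(u)e^{\lambda(u)}$, with $p$ a complex
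polynomial and $\lambda$ a complex-valued linear form.

\begin{lemma}\label{feq}
Let $z,z':\reals^q\to\C$ be exponential polynomials, with $z$ not affine. Say that $x\in\C$
\emph{fits} $r\in\reals^q$ if $|z(u)-x|=|z'(u+r)-x|$ for all $u$. Suppose that some real-analytic
function $x(r)$ fits $r$ for all $r$ near $0$, and that there are three non-collinear points,
each of which fits some $r$. Then the images of $z$ and $z'$ lie on one special curve. If it is a
lima\c con and $z(0)\ne z'(0)$, then $(x(0),z(0),z'(0))$ is regular for it.
\end{lemma}

\paragraph{Hulls.}
Let $F$ be a set of $\Theta(n)$ points in $\C^q$. An irreducible variety $V\supset F$ of bounded
degree is a \emph{hull} of $F$ if, for each fixed $D$, the proper subvarieties of $V$ defined by
equations of degree at most $D$ contain, uniformly, $o(n)$ points of $F$. Some subset of
$\Omega(n)$ points of $F$ has a hull: among all subsequences, and all irreducible varieties of
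bounded degree containing $\Omega(n)$ points of $F$, take one of least dimension. Further subsets
of size $\Omega(n)$ have the same hull. If $F,F'$ have hulls $V,V'$, then a polynomial of bounded
degree that vanishes at $\Omega(n^2)$ points of $F\times F'$ vanishes on $V\times V'$, as one
sees by fixing each variable in turn.

\section*{Proof of Theorem \ref{main}}

In this section we assume Theorem \ref{main2}.

\paragraph{The model polygons.}
Each vertex of a regular $N$-gon determines $\lfloor N/2\rfloor$ distances. Consider an
alternating $2m$-gon with $m$ large, and put $\theta=\pi/m$. Let $x$ be a vertex of modulus
$\rho$, and let $\rho_j\in\{1,r\}$ now denote the modulus of the vertices $j$ steps away from the
vertex opposite to $x$. Their squared distance from $x$ is
$$
D_j=\rho^2+\rho_j^2+2\rho\rho_j\cos j\theta,\qquad 0\le j\le m-1 .
$$
Let $j\le m-2$. If $\rho_j=1$ then
$D_j-D_{j+1}=1-r^2+2\rho[\cos j\theta-r\cos(j+1)\theta]$. The bracket is affine in $r$ and is
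positive at $r=\cos\theta$ and at $r=1$, so $D_j>D_{j+1}$. If $\rho_j=r$ and $j\ge1$ then
$D_j-D_{j+1}=r^2-1+2\rho[r\cos j\theta-\cos(j+1)\theta]$. This bracket equals
$\sin\theta\sin j\theta$ at $r=\cos\theta$, and is at least $\cos\theta-\cos2\theta$ at $r=1$.
Both values are at least $\sin^2\theta$, so $D_j-D_{j+1}>(2\rho-1)\sin^2\theta>0$.

Since also $D_0>D_2$, the only possible coincidence is $D_0=D_1$, at the $m$ vertices with
$\rho_0=r$. These have $\rho=1$ for odd $m$ and $\rho=r$ for even $m$. The coincidence reads
$r^2+2\rho r=1+2\rho\cos\theta$. This is the condition in Theorem \ref{main}, and it has exactly
one solution in $(\cos\theta,1)$. Hence the theorem holds for regular and alternating polygons.

\paragraph{Missing and extra points.}
Let $|P|=n\to\infty$ and $S(P)\le\binom n2$. By Theorem \ref{main2} there is a regular or
alternating $N$-gon $R$, centered at $0$, such that $\mu=|R\setminus P|$ and
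$\eta=|P\setminus R|$ are $o(n)$. It remains to show that $\mu=\eta=0$.

We claim that, for each $e\in P\setminus R$, only $O(n^{4/5})$ points $x\in R$ satisfy
$|x-e|=|x-y|$ for some $y\in R$. Fix $\rho=|x|$ and $\rho'=|y|$. Convex position gives $e\ne0$.
Also $|e|\ne\rho'$, for otherwise $e$ would be $y$ or its mirror image in the line $0x$, and both
lie in $R$. With $t=\arg x-\arg e$, the angle between $x$ and $y$ is
$$
f(t)=\arccos(A\cos t+B),\qquad A=\frac{|e|}{\rho'},\quad B=\frac{\rho'^2-|e|^2}{2\rho\rho'} .
$$
As $AB\ne0$, the function $f'(t)^2=A^2\sin^2t/(1-(A\cos t+B)^2)$ is a nonconstant rational
function of $\cos t$. So the domain of $f$ in $[0,2\pi]$ splits into $O(1)$ intervals of strict
convexity or concavity. Both $t$ and $f(t)$ lie in progressions of difference $2\pi/N$, and
Corollary~\ref{conv} proves the claim.

Now count the distances from the $n-\eta$ points of $R\cap P$. Within $R$ they determine in
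total at least $\binom N2-\mu N/2=(n-\eta)(N-1)/2-\mu/2$ distances. A distance from $x$ is lost
in $P$ only if a vertex and its mirror image in $0x$ are both missing, which happens at most
$\mu^2+\mu$ times altogether. By the claim, the extra points add at least
$(n-\eta)\eta-O(\eta n^{4/5})-\eta^2$ distances, where the last term accounts for pairs of extra
points equidistant from $x$.

Finally, each extra point determines at least $n/4-o(n)$ distances, since at least $n/2-o(n)$
points of $P$ lie on one circle about $0$. Using $N=n+\mu-\eta$, we get
$$
S(P)\ge\binom n2+\frac{n\mu}2+\frac{n\eta}4-o(n)(\mu+\eta).
$$
Thus $\mu=\eta=0$ for large $n$. \qed

\section*{Dense families of isosceles triples}

A \emph{family} is a set of triples $(x,y,y')\in P^3$, with $y\ne y'$ and $|x-y|=|x-y'|$, no two
of which share $(x,y)$ or $(x,y')$. We call $x$ the \emph{apex}, and $y,y'$ the \emph{left} and
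\emph{right} points. A family is \emph{dense} if it has $\Omega(n^2)$ triples. It is \emph{tame}
if, along a subsequence, $\Omega(n^2)$ of its triples are regular for a single special curve. It
is \emph{left-monotone} if its left points can be ordered so that their distances from each of
its apexes strictly increase; \emph{right-monotone} is defined similarly.

\begin{lemma}\label{mono}
A dense family whose left (right) points lie on a curve of bounded degree has a dense
left-monotone (right-monotone) subfamily.
\end{lemma}

\begin{proof}
We may assume that the curve is irreducible. Remove its singular points and cut it into $O(t)$
smooth arcs, each with at most $n/t$ points of $P$. The distance from $x$ has $O(1)$ critical
points on the curve, unless the curve is a circle about $x$. So for all but $O(n^2/t+n)$ triples,
the distance from the apex is strictly monotone on the arc containing the left (right) point.
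Take $t$ to be a large constant, and keep the most popular arc and direction.
\end{proof}

\begin{prop}\label{A}
A dense family $\Delta$ that is left-monotone and right-monotone is tame.
\end{prop}

\begin{proof}
Let $X,Y,Y'$ be the sets of apexes, left points and right points. Keeping a quarter of $\Delta$,
we may assume that $Y\cap Y'=\emptyset$. Order $X$ along the polygon, and $Y,Y'$ as in the
definition of monotonicity.

If each of $X,Y,Y'$ is cut into at most $t$ blocks of consecutive points, then $\Delta$ meets at
most $6t^2$ of the resulting \emph{boxes} $I\times J\times J'$. Indeed, if a box contains a triple
with apex $x$, then the intervals spanned by the distances from $x$ to $J$ and to $J'$ overlap.
For the first point of $I$, this overlap holds for at most $2t$ pairs $(J,J')$. For fixed
$(J,J')$, it says that $x$ lies in two given half-planes, so its truth value changes at most four
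times along $X$.

\paragraph{Linear maps.}
Take blocks of $\ell$ points. A box holds at most $\ell^2$ triples, so $\Omega(n^2/\ell^2)$ boxes
hold $\Omega(\ell^2)$ triples each, with constants independent of $\ell$. Fix $\ell$ large. By
the K\H ov\'ari--S\'os--Tur\'an theorem, each such box contains nine triples $(x_{jk},y_j,y'_k)$,
$1\le j,k\le3$, with the $y_j$ distinct and the $y'_k$ distinct. For a set $\E$ of $\Omega(n^2)$
boxes $(I,J,J')$, these points occupy the same positions in their blocks. Thus the $x_{jk}$
depend only on $I$, the $y_j$ only on $J$, and the $y'_k$ only on $J'$. In $\E$, the block $I$ and
either of $J,J'$ determine the other, and $J,J'$ leave at most two choices for $I$.

Put $\hat y=(|y|^2,y)$ and $\tilde x=(1,-2x)$, both in $\reals^3$, and let
$v_J=(\hat y_1,\hat y_2,\hat y_3)$ and $v'_{J'}=(\hat y'_1,\hat y'_2,\hat y'_3)$. The nine
equalities of distances become the linear equations
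$\langle\tilde x_{jk},\hat y_j\rangle=\langle\tilde x_{jk},\hat y'_k\rangle$. The three apexes in
a row or a column are distinct, hence non-collinear. So these equations define an invertible
linear map $T_I$ of $\reals^9$, with
$$
T_Iv_J=v'_{J'}\qquad\text{for }(I,J,J')\in\E .
$$
Write $x_I=x_{11}$. For $v\in\reals^9$, let $\hat y(v)$ and $y(v)$ be the coordinates of $v$ in
the positions of $\hat y_1$ and $y_1$.

Shrinking $\E$ by a constant factor, we may assume that the $v_J$ have a hull $V$, that the
$v'_{J'}$ have a hull $V'$, and that every $I$ that occurs does so $\Omega(n)$ times. Then
$T_IV\subset V'$ and $T_I^{-1}V'\subset V$, so $T_IV=V'$. At the real points of $V$ and $V'$ we
have $\hat y(v)=(|y(v)|^2,y(v))$. Let $E,E'$ be the real spans of the $v_J$ and of the $v'_{J'}$,
and regard $T_I$ as an isomorphism $E\to E'$. At most two indices $I$ give the same map, since
their points $x_I$ lie on a common bisector. We keep $\Omega(n)$ indices whose maps have a
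hull~$\T$.

For $T\in\T$, consider the linear system in the unknown point $x$
\begin{equation}\label{system}
\langle\tilde x,\ \hat y(v)-\hat y(Tv)\rangle=0\qquad\text{for all }v\in E .
\end{equation}
It is solved by $x_I$ when $T=T_I$. After discarding $o(n)$ indices, its coefficient matrix and
its augmented matrix attain their maximal ranks on $\T$ at every $T_I$. Hence $x_I$ extends
locally to a real-analytic solution along any real-analytic family of real maps in $\T$
through~$T_I$.

Let $H$ be the group of those $g\in GL(E)$ that satisfy $gV=V$ and $\T g=\T$, and that commute
with $T^{-1}T'$ for all invertible $T,T'\in\T$. Since $g=T^{-1}(Tg)$, this group is abelian. It is
semialgebraic of bounded complexity, so its identity component $H^+=\exp\mathfrak h$ has bounded
index. In each coset $T_IH$, keep only the indices in the most popular coset of $H^+$. We still
have $|\E|=\Omega(n^2)$, and now $T_I^{-1}T_{I^*}\in H$ implies $T_I^{-1}T_{I^*}\in H^+$.

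\paragraph{The multiplicity of the maps.}
Let $L$ be a large constant; the implied constants below do not depend on it. Merge runs of $L$
consecutive blocks into \emph{superblocks}. Then $\E$ meets $O(n^2/L^2)$ superboxes. In a
superbox with $e$ elements of $\E$, let $B_I$ and $B'_I$ be the sets of the $J$ and of the $J'$
that occur with $I$. Two applications of the Cauchy-Schwarz inequality give
$$
\sum_{I,I^*}|B_I\cap B_{I^*}|\,|B'_I\cap B'_{I^*}|\ge\frac1{L^2}\Big(\sum_I|B_I|^2\Big)^2
\ge\frac{e^4}{L^4}.
$$
By H\"older's inequality, the total over all superboxes is $\Omega(n^2L^2)$. There are at most
$nL$ pairs $(I,I^*)$ in a common superblock. Each contributes at most $L$ times the smaller of
$\sum|B_I\cap B_{I^*}|$ and $\sum|B'_I\cap B'_{I^*}|$, where the sums run over superboxes and are
at most $n$. Hence both sums are $\Omega(n)$ for $\Omega(nL)$ pairs, which we call \emph{linked}.

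For a linked pair, put $g=T_I^{-1}T_{I^*}$ and $g'=T_{I^*}T_I^{-1}$. The graph of $g$ contains
$\Omega(n)$ of the at most $nL$ pairs $(v_{J^*},v_J)$ with $J^*,J$ in a common superblock. Two
distinct linear maps on $E$ agree at only $o(n)$ of the $v_J$. So there are only $O(L)$ distinct
maps $g$, and similarly $O(L)$ distinct maps $g'$.

Discard the linked pairs for which $(g,g')$ has multiplicity less than $n/L^2$. There are $O(n)$
of these, so $\Omega(nL)$ linked pairs remain. For each remaining $(g,g')$, at least $n/L^3$
indices $I$ satisfy $T_Ig=g'T_I\in\T$. Since $\T$ is a hull, $Tg=g'T\in\T$ for all $T\in\T$. It
follows that $g\in H$, and therefore $g\in H^+$. Let $\Sigma$ be the set of the remaining maps
$g$. Some $I$ has $\Omega(L)$ linked partners, so $|\Sigma|=\Theta(L)$.

\paragraph{The orbits.}
Call $v\in E$ \emph{flat} if $u\mapsto y(\exp(u)v)$ is affine on $\mathfrak h$. The flat vectors
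form a subspace, so either all the $v_J$ are flat or only $o(n)$ are. Suppose that all are.
Consider the pairs $(g,v_J)$, $g\in\Sigma$, with $gv_J=v_{J^*}$ for some $J^*$ in the superblock
of $J$. There are $\Omega(nL)$ of them, even if we omit the $o(n)$ vectors $v_J$ at which two
elements of $\Sigma$ agree.

Group the $v_J$ into classes according to superblock and $H^+$-orbit. A class of size $m$ carries
at most $m^2$ of the pairs. Within the class, $y(gv)-y(v)$ depends only on $g$, and it is a nonzero
difference of points of $P$ unless $gv=v$. So the class also carries at most $m+2|\Sigma|$ pairs.
Together these bounds give $O(m\sqrt L)$ pairs per class and $O(n\sqrt L)$ in all, which is a
contradiction for large $L$. Thus only $o(n)$ of the $v_J$ are flat.

There are $\Omega(n)$ indices $I$ with at least three linked partners. Hence $\Omega(n)$ non-flat
vectors $v_J$ each occur in $\E$ with $\Omega(n)$ such indices. For these $J$ and $I$, apply
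Lemma~\ref{feq} to
$$
z(u)=y(\exp(u)v_J),\qquad z'(u)=y(T_I\exp(u)v_J),\qquad u\in\mathfrak h .
$$
These are exponential polynomials, as $\mathfrak h$ is abelian. A solution of \eqref{system} for
$T=T_I\exp(r)$ fits $r$. This supplies the function $x(r)$, with $x(0)=x_I$, and the linked
partners $I^*$ supply three non-collinear points $x_{I^*}$.

We obtain a special curve that depends only on $z$, hence only on $J$. It contains $\Omega(n)$ of
the points $y(v'_{J'})$, hence all of them, so it does not depend on $J$ either. The $\Omega(n^2)$
triples $(x_I,y(v_J),y(v'_{J'}))\in\Delta$ that we have considered are regular for it, except for
$O(n)$ whose apex may be the center of a circle.
\end{proof}

Monotonicity can fail badly: if a small cluster of vertices faces a nearly circular arc centered
at the cluster, the distances along the arc may oscillate arbitrarily. The next two results
dispense with monotonicity when the apexes lie on a curve.

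\begin{lemma}\label{twin}
Let $\Delta$ be a dense family whose apexes lie on a curve $\Gamma$ of bounded degree. Suppose
that an injective map $y\mapsto y^*\ne y$ into the plane satisfies $|x-y^*|=|x-y'^*|$ for all
$(x,y,y')\in\Delta$. Then $\Delta$ is tame.
\end{lemma}

\begin{proof}
We complexify, extending the inner product bilinearly. We may assume that $\Gamma$ is
irreducible, that the points $M=(y,y^*)$ have a hull $V\subset\C^4$, and that the points
$M'=(y',y'^*)$ have a hull $V'$. By convex position, $\Gamma$ is not a line. The two equalities of
distances define a subvariety of $\Gamma\times V\times V'$; let $Z$ be a component that carries
$\Omega(n^2)$ triples. By the hull property, $Z$ projects dominantly to $V\times V'$ and to
$\Gamma\times V$. The first projection is generically finite, so near a generic point of $Z$ the
apex $x$ is an analytic function of $(M,M')$. Differentiating in $M$ gives
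$$
\langle y-x,dy\rangle=\langle y-y',dx\rangle,\qquad
\langle y^*-x,dy^*\rangle=\langle y^*-y'^*,dx\rangle .
$$
As $dx$ is tangent to $\Gamma$, the two left-hand sides are linearly dependent forms on the
tangent space of $V$ at $M$. For generic $M$ this holds for generic, and hence all, $x\in\Gamma$.

Suppose that $y:V\to\C^2$ is dominant. Take $M$ generic, so that $y\notin\Gamma$ and $y^*\ne y$.
On any two-dimensional space of tangent vectors on which $dy$ is an isomorphism, write
$dy^*=A\,dy$. The polynomial $\det(y-x,\,A^{\sf T}(y^*-x))$ has degree at most $2$ in $x$, and
vanishes on $\Gamma$ and at $y$. So it vanishes identically. Expand it in $y-x$. The quadratic part
shows that $A$ is scalar, and the linear part then shows that $A=0$. Such spaces span the tangent
space, so $y^*$ is constant on $V$, contrary to injectivity.

Hence the left points lie on a curve of bounded degree, and by symmetry so do the right points.
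Lemma~\ref{mono} and Proposition~\ref{A} complete the proof.
\end{proof}

Since the lemma holds for all sequences, it holds uniformly. That is, if $|\Delta|\ge cn^2$ and $n$
is large, then $\delta n^2$ triples are regular for one special curve, where $\delta>0$ depends only
on $c$ and $\deg\Gamma$.

\begin{prop}\label{B}
A dense family $\Delta$ whose apexes lie on a curve of bounded degree is tame.
\end{prop}

\begin{proof}
Let $L_0$ be a large constant, and put $L_{k+1}=L_k\lceil\sqrt{L_k}\,\rceil$. The implied constants
below do not depend on $L_0$. Cut the apexes, in their order along the polygon, into nested
\emph{$k$-blocks} of $L_k$ points. For each block $I$, rank the points of $P$ by their distance
from the first point of $I$, breaking ties arbitrarily.

\paragraph{Windows.}
We claim that, for each $k$ and each integer $K\ge1$, only $O(n^2/K)$ triples $(x,y,y')$ have $y$
and $y'$ more than $KL_k$ apart in the ranking of the $k$-block of $x$. Call a pair of points
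\emph{active} for $I$ if its bisector meets the boundary arc spanned by $I$. A pair is active for
at most two $k$-blocks. If $x\in I$ then, by continuity, each point ranked between $y$ and $y'$
forms an active pair with $y$ or with $y'$. So $y$ or $y'$ lies in at least $KL_k/2$ pairs that
are active for $I$. There are $O(n^2/(KL_k))$ such combinations of a block and a point, and each
is involved in at most $2L_k$ triples. This proves the claim.

Delete these triples for every $k$, with $K=K_k$, where $K_0$ is a large constant independent of
$L_0$, and $K_k=\lceil L_k^{1/10}\rceil$ for $k\ge1$. At least half of $\Delta$ remains. The
\emph{windows} of a $k$-block are the intervals of $3K_kL_k$ consecutive ranks that start at
multiples of $K_kL_k$, truncated at both ends of the ranking. Assign each triple to the window
that has $y$ in its middle third. That window also contains $y'$.

\paragraph{The smallest scale.}
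There are $O(n^2/L_0^2)$ pairs $(I,W)$ of a $0$-block and one of its windows, each with $O(L_0^2)$
triples. So $\Omega(n^2/L_0^2)$ of them have $\Omega(L_0^2)$ triples. The \emph{pattern} of $(I,W)$
records, for each of its triples, the apex and the positions of $y,y'$ in $W$. For fixed $I$ the
number of possible patterns is bounded. Hence, for all but $o(n^2)$ of the pairs $(I,W)$, another
window $W^*$ of $I$ has the same pattern.

Map each point of $W$ that occurs in the pattern to the point of $W^*$ in the same position, and
apply the uniform version of Lemma~\ref{twin} to $I\cup W$. It gives $\Omega(L_0^2)$ triples that
are regular for one special curve, and we \emph{label} them with that curve. In total at least
$\delta n^2$ triples are labeled, where $\delta>0$ is independent of $L_0$. Discard the others.

\paragraph{Passing to larger scales.}
Call a triple \emph{$k$-heavy} if at least $L_k^{9/10}$ triples share its left point, its label and
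its $k$-block. A $0$-block and a left point determine the label, so all but $O(n^2L_0^{-1/10})$
triples are $0$-heavy.

Fix a $(k+1)$-block, and consider the pairs $(y,\gamma)$ formed by the left point and the label of
its $k$-heavy triples. Such a curve $\gamma$ contains at least $h=L_k^{9/10}/2$ points of the window
$W$ of $y$ for this block, and $|W|=O(L_k^{1.65})$ is much smaller than $h^2$. In any collection of
at most $h/32$ of these curves, each curve has at least half of its points of $W$ to itself. The
collection therefore has at most $2|W|$ incidences with $W$, and at most
$2|W|/h<\lfloor h/32\rfloor$ members. So the bound $2|W|$ applies to all these curves together.
Summing over the windows, we find at most $6n$ pairs $(y,\gamma)$.

If $L_{k+1}\le n$, it follows that only $O(n^2L_{k+1}^{-1/10})$ triples are $k$-heavy but not
$(k+1)$-heavy. For large $L_0$, all these losses add up to less than $\delta n^2/2$. Take the last
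$k$ with $L_k\le n$. There is a single $(k+1)$-block, so at least $\delta n^2/2$ triples belong to at
most $6n$ pairs $(y,\gamma)$. Hence $\Omega(n^2)$ triples have labels that contain $\Omega(n)$ points
of $P$. There are only $O(1)$ such curves, so $\Delta$ is tame.
\end{proof}

\section*{Proof of Theorem \ref{main2}}

Let $|P|=n\to\infty$ and $S(P)\le(1/2+o(1))n^2$. We must show that, along a subsequence, $P$ differs
in $o(n)$ points from a regular or an alternating polygon.

Choose special curves $\gamma_1,\gamma_2,\ldots$ greedily, so that the set $A_i$ of the points of $P$
that lie on $\gamma_i$ and on no earlier curve is as large as possible. We may assume that
$|A_i|/n\to a_i$ for every $i$. Put $a_0=1-\sum_{i\ge1}a_i$ and
$P_0=P\setminus\bigcup_{i\le k_n}A_i$, where $k_n\to\infty$ so slowly that $|P_0|/n\to a_0$. Every
special curve contains at most $n/k_n=o(n)$ points of $P_0$.

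Let $s_i(x)\le(|A_i|+1)/2$ be the number of unordered pairs in $A_i$ that form with $x$ a regular
triple for $\gamma_i$. We may assume that the limits
$$
\delta_i=\lim\frac1{n^2}\sum_{x\in P}\left(\frac{|A_i|}2-s_i(x)\right)\ge0
$$
exist.

\paragraph{Directions.}
Suppose that $a_0>0$. List $P_0$ counterclockwise, with periodic indices, and let $p(s)$ be the point
of index $\lfloor s|P_0|\rfloor$. Let $\tau_n(s)$ be the direction of the edge of $P_0$ that leaves
$p(s)$, and let $\theta_n(s,t)$ be the direction of $p(t)-p(s)$, for $s<t<s+1$. Lift them to
$\reals$ so that $\tau_n(0)\in[0,2\pi)$, $\tau_n(s+1)=\tau_n(s)+2\pi$ and
$\tau_n(s)\le\theta_n(s,t)\le\tau_n(t)$. They are nondecreasing in each variable. Along a subsequence
they converge to monotone functions $\tau,\theta$ at all continuity points of the latter, and so
almost everywhere.

Put $\alpha=\theta(s,t)-\tau(s)$ and $\beta=\tau(t)-\theta(s,t)$; both lie in $[0,\pi]$. Call the
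ordered pair $(s,t)$ \emph{good} if $\beta\ne\pi/2$. The reversed pair is good exactly when
$\alpha\ne\pi/2$. Almost every good pair has a rectangular neighborhood on which, for large $n$, the
angle between chord and edge stays on one side of $\pi/2$. On such a \emph{monotone rectangle}, the
distances from all the points $p(s)$ vary strictly monotonically, and in the same direction, along
the points $p(t)$.

Let $\sigma$ be the probability that a uniformly random ordered pair is good. Let $\psi\in[0,\pi]$ be
the angle between the directions $\tau(s)$ and $\tau(t)$. If $\psi<\pi/2$, then $\alpha+\beta$ is
less than $\pi/2$ or greater than $3\pi/2$, and both orders of the pair are good. If neither order is
good then $\psi=\pi$. With $\nu$ the distribution of $\tau$ modulo $2\pi$, we obtain
\begin{align}
2\sigma-1&\ge\Pr[\psi<\pi/2]-\Pr[\psi=\pi]\nonumber\\
&=\Pr[0<\psi<\pi/2]+\frac12\sum_\varphi\big(\nu(\{\varphi\})-\nu(\{\varphi+\pi\})\big)^2\ge0 .
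\label{sigma}
\end{align}

\paragraph{The basic inequality.}
Fix $k$, and fix finitely many monotone rectangles that cover the good pairs up to measure $\eps$.
For $x\in P_0$, let $W(x)$ be the set of the points of $P_0$ that these rectangles pair with $x$
(take $W(x)=\emptyset$ if $a_0=0$). For $x\in A_1\cup\dots\cup A_k$, let $W(x)=P_0$. Form $W^+(x)$
from $W(x)\cup A_1\cup\dots\cup A_k$ by removing one point of each pair counted by
$s_1(x),\ldots,s_k(x)$. We claim that, summing over these points $x$,
\begin{equation}\label{inj}
\sum_x\big|\{|x-y| : y\in W^+(x)\}\big|=\sum_x|W^+(x)|-o(n^2).
\end{equation}

To see this, list in some order the points of $W^+(x)$ at each given distance from $x$, and form a
triple from $x$ and every two consecutive ones. If \eqref{inj} fails, this family is dense. Pass to a
dense subfamily whose apexes lie all in one $A_i$ or all in $P_0$. In the first case it is tame by
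Proposition~\ref{B}. In the second case we may assume that its left points come from one curve or one
monotone rectangle, and similarly its right points. It is then tame by Lemma~\ref{mono} and
Proposition~\ref{A}.

The resulting special curve contains $\Omega(n)$ points of $P_0\cup A_1\cup\dots\cup A_k$, so it is
$\gamma_i$ for some $i\le k$. All but $O(n)$ of the regular triples then have both $y$ and $y'$ in
$A_i$, contrary to the construction of $W^+(x)$. This proves \eqref{inj}.

Letting $k\to\infty$ and $\eps\to0$ in \eqref{inj}, we get
$$
\frac12\ge a_0(1-a_0)+\sigma a_0^2+\frac{1-a_0}2+\sum_i\delta_i
=\frac12+\frac{a_0(1-a_0)}2+\Big(\sigma-\frac12\Big)a_0^2+\sum_i\delta_i .
$$
Hence every $\delta_i$ is zero, and either $a_0=0$, or $a_0=1$ and $\sigma=1/2$.

\paragraph{The case $a_0=1$.}
Here equality holds throughout \eqref{sigma}. So $\nu$ consists of two opposite atoms, or of four
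atoms at right angles. Let $\Lambda_0,\ldots,\Lambda_3$ be the corresponding open parameter arcs in
cyclic order, with $\Lambda_1,\Lambda_3$ absent in the first case. Equality also shows that almost
every pair from opposite arcs is good in neither order, and that almost every pair from arcs at right
angles is good in only one order.

By monotonicity, and uniformly on compact subarcs, the chords between $\Lambda_0$ and $\Lambda_2$ are
asymptotically perpendicular to the chords within either arc. So compact subarcs of $\Lambda_0$ and
$\Lambda_2$ give two clusters at distance $(1+o(1))h$, each of diameter $o(h)$, for some $h=h(n)$.

If there are four arcs, the same holds for $\Lambda_1$ and $\Lambda_3$ with a distance $w$, and we may
assume that $w\le h$. Fix generic parameters in the four arcs, giving points $x_0,\ldots,x_3$. The
diagonals of this quadrilateral are asymptotically perpendicular and cross at a point $q$; say that
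$|x_0-q|\ge|x_2-q|$. Each side is asymptotically parallel to a diagonal. Since $w\le h$, the sides
$x_0x_1$ and $x_0x_3$ must be asymptotically parallel to $x_0x_2$, and so $x_1$ and $x_3$ are within
$o(h)$ of $q$.

In both cases, then, the cluster of $\Lambda_2$ is at distance $(1+o(1))h$ from the cluster of
$\Lambda_0$, and within $(1/2+o(1))h$ of all the other clusters. Choose the monotone rectangles with
closures inside products of the open arcs; none lies in $\Lambda_2\times\Lambda_0$. Let $B_0,B_2$ be
sets of $b=\Omega(n)$ points from fixed compact subarcs of $\Lambda_0,\Lambda_2$. For $x\in B_2$, the
distances to $B_0$ exceed all those counted in \eqref{inj}, taken with $k=0$. At most $3b^2$ triples in
$B_2\times B_0^2$ have two equal distances from their first point. By the Cauchy-Schwarz inequality,
the new distances number at least $b^2/3$ in total. So $S(P)\ge(1/2-\eps-o(1))n^2+b^2/3$, which is a
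contradiction for small $\eps$.

\paragraph{The case $a_0=0$.}
Fix $i$ with $a_i>0$, and write $A=A_i$. Since $\delta_i=0$, all but $o(n)$ points $x$ satisfy
$s_i(x)=|A|/2-o(n)$, uniformly. For a lima\c con, $s_i(x)=0$ off one circle, and so at almost all points
of $A$ itself. Thus $\gamma_i$ is a circle, which we identify with $\reals/2\pi\mathbb Z$. For each of
the above points $x$, the reflection $t\mapsto\varphi-t$ in the line through $x$ and the center maps all
but $o(n)$ points of $A$ into $A$. The set $\Phi$ of these values $\varphi$ has at least $n/2-o(n)$
elements.

Put $D=\Phi-\Phi$, and let $jD$ be its $j$-fold sumset. For fixed $j$, every $t\in jD$ satisfies
$|A\setminus(A+t)|=o(n)$. As $\sum_t|A\cap(A+t)|=|A|^2$, this gives $|jD|\le2|A|$. If $3jD$ is not a
group, then the sets $D,2D,\ldots,3jD$ strictly increase. Choosing $t_l\in3lD\setminus(3l-1)D$ for
$1\le l\le j$, we get $j$ disjoint sets $t_l+D$ inside $(3j+1)D$, which is impossible for $j=5$. So
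$K=15D$ is a finite group, of order at least $n/2-o(n)$. Summing over the cosets $C$ of $K$, we have
$$
\sum_C|C\cap A|\,|C\setminus A|=\sum_{t\in K}|A\setminus(A+t)|=o(n)|K| .
$$
Hence $A$ differs in $o(n)$ points from a union of cosets, each of which is a regular polygon with at
least $n/2-o(n)$ vertices. A point $t$ of $\gamma_i$ gives $\varphi=2t$, and $\Phi$ lies in one coset of
$K$. So all the reflections in $\Phi$ are symmetries of each of these polygons.

As $\sum_i a_i=1$, we obtain one or two polygons in all. If there is one, we are done. Otherwise, call
them $R_1,R_2$, with centers $o_1,o_2$ and with $N_1,N_2=n/2+o(n)$ vertices. All but $o(n)$ vertices of
each lie on axes of symmetry of the other. The angular gaps of $P\cap R_j$ are $o(1)$, so convex
position places all of $P$ within relative distance $o(1)$ of each circumcircle. In particular,
$d=|o_1-o_2|$ is smaller than the radius $\rho$ of $R_2$.

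Suppose that $d>0$. Measure angles from the direction of $o_2-o_1$. The point at angle $t\in[0,\pi]$ on
the circle of $R_2$ is seen from $o_1$ in the direction $f(t)=\arg(d+\rho e^{it})$, and
$$
f'(t)=\frac12+\frac{\rho^2-d^2}{2(\rho^2+d^2+2\rho d\cos t)}
$$
is strictly increasing. But $f$ maps $\Omega(n)$ terms of a progression of difference $2\pi/N_2$ into a
progression of difference $\pi/N_1$, contrary to Corollary~\ref{conv}. Thus $o_1=o_2$.

Two consecutive vertices of $R_2$ lie on axes of $R_1$, so $N_2$ divides $2N_1$, and hence
$N_1=N_2=m$. The common center is interior to the polygon $P$, so no ray from it contains two points of
$P$. Therefore $R_2$ is rotated by $\pi/m$ relative to $R_1$. Some three consecutive vertices of
$R_1\cup R_2$, with the smaller radius in the middle, belong to $P$. So the ratio of the smaller radius
to the larger exceeds $\cos(\pi/m)$, and $R_1\cup R_2$ is regular or alternating. \qed

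\appendix

\section*{Appendix: Circles and lima\c cons}

Here we prove Lemma \ref{feq}. We compare coefficients, as functions of $u$, in
\begin{equation}\label{fit}
|z(u)-x|^2=|z'(u+r)-x|^2 .
\end{equation}
Products of monomials and distinct exponentials are linearly independent on every open set. In
particular, if $\mu\ne0$ and $A=e^{i\mu(r)}B$ on an open set of values of $r$, with $A,B$ independent of
$r$, then $A=B=0$. Note also that \eqref{fit} is symmetric under $(z,z',r)\mapsto(z',z,-r)$.

\subsection*{Reduction to trigonometric polynomials}

Put $x=x(r)$ in \eqref{fit} and differentiate at $r=0$. This gives
$\nabla|z'-x(0)|^2=O(|z'-x(0)|)$, so $z$ and $z'$ grow at most linearly. Hence
$$
z(u)=\sum_\lambda(p_\lambda(u)+z_\lambda)e^{i\lambda(u)},
$$
where the \emph{frequencies} $\lambda$ are real linear forms and the $p_\lambda$ are complex-valued
linear forms. The same holds for $z'$. Order the frequencies by a generic linear functional.

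The terms of degree $2$ in \eqref{fit} do not involve $x$, so those of nonzero frequency vanish on both
sides. Considering the difference of the largest and smallest $\lambda$ with $p_\lambda\ne0$, we see
that the parts of degree $1$ of $z$ and $z'$ are single terms $pe^{i\lambda}$ and $p'e^{i\lambda'}$,
with $|p|=|p'|$.

Suppose that $p\ne0$, and fix $u$ with $p(u)\ne0$. The terms of degree $1$ and frequency $0$ show that
the nonzero linear form $r\mapsto{\rm Re}(\overline{p'(r)}p'(u))$ is an affine function of $x(r)$. If
$\lambda,\lambda'\ne0$, then $x$ does not occur in these terms, which is impossible. If
$\lambda\ne0=\lambda'$, the terms of degree $1$ and frequency $\lambda$ give
$\overline{x(r)}=A+Be^{i\lambda(r)}$. A nonzero linear form then equals a trigonometric polynomial,
which is again impossible. By symmetry, $\lambda=\lambda'=0$.

For $\mu\ne0$, the terms of degree $1$ and frequency $\mu$ now do not involve $x$, so
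$\bar pz_\mu+p\overline{z_{-\mu}}=0$. Thus $z_\mu\ne0$ if and only if $z_{-\mu}\ne0$, and likewise for
$z'$. Since $z$ is not affine, the largest frequency $\mu$ that occurs in $z$ or $z'$ is positive.
Frequency $2\mu$ gives $z_\mu\overline{z_{-\mu}}=e^{2i\mu(r)}z'_\mu\overline{z'_{-\mu}}$, so both
products vanish, a contradiction. Hence $p=p'=0$.

\subsection*{Proof of Lemma \ref{feq}}

The constant term of \eqref{fit} is an affine equation in $x$ that holds at three non-collinear points.
It follows that $z_0=z'_0$, which we translate to $0$, and that
\begin{equation}\label{pars}
\sum_\lambda|z_\lambda|^2=\sum_\lambda|z'_\lambda|^2\ne0 .
\end{equation}
If $x(r)\equiv0$ then $|z|=|z'|$ is constant, and we are done. So assume that $x=x(r)\ne0$ for generic
$r$. Let $m_\mu,m'_\mu$ be the coefficients of $|z|^2,|z'|^2$, and put $e_\mu=e^{i\mu(r)}$. For
$\mu\ne0$,
\begin{equation}\label{coef}
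m_\mu-\bar xz_\mu-x\overline{z_{-\mu}}
=e_\mu\big(m'_\mu-\bar xz'_\mu-x\overline{z'_{-\mu}}\big).
\end{equation}
Let $N>0$ be the largest frequency in \eqref{fit}. Its coefficient in $|z-x|^2$ is a nonzero constant
times $1$, $\bar x$ or $x$, according as the frequencies of $z$ have both signs, are all positive, or
are all negative. The same applies to $z'$. The two types differ, because $e_N$ is not constant.

Suppose that $z$ has frequencies of both signs. Then $x$ is a nonzero multiple of $e_N$ or of $e_{-N}$.
The largest frequency $\mu$ of $z$ satisfies $0<\mu<N$. As functions of $r$, the two sides of
\eqref{coef} have frequencies in the disjoint sets $\{0,\pm N\}$ and $\{\mu,\mu\pm N\}$. So $z_\mu=0$, a
contradiction. The same argument applies to $z'$.

Reversing the order if necessary, we may therefore assume that $z$ has only positive frequencies and
$z'$ only negative ones. Put $w_\mu=\overline{z'_{-\mu}}$ and $\kappa=w_N/z_N$. The case $\mu=N$ of
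\eqref{coef} gives $\bar x=\kappa e_Nx$, so $|\kappa|=1$, and \eqref{coef} becomes
\begin{equation}\label{coef2}
x(e_\mu w_\mu-\kappa e_Nz_\mu)=e_\mu m'_\mu-m_\mu\qquad(\mu>0).
\end{equation}
If one of $z,z'$ has a single term then, by \eqref{pars}, so does the other, and both lie on the circle
of radius $|z_N|$ about $0$. Otherwise, let $j<N$ be the smallest frequency of $z$, and put $k=N-j$.
Then $m_k=z_N\overline{z_j}\ne0$. Eliminating $x$ between the cases $\mu=j$ and $\mu=k$ of
\eqref{coef2} yields
$$
(m'_k-m_ke_{-k})(w_j-\kappa z_je_k)=(m'_j-m_je_{-j})(w_k-\kappa z_ke_j).
$$
Suppose that $j\ne k$. Then both sides are constant. On the left this forces $w_j=m'_k=0$, and the
constant is $\kappa m_kz_j\ne0$. On the right it then forces exactly one of $w_k,z_k$ to vanish. By
\eqref{coef2} with $\mu=k$, the function $x$ is a multiple of $e_{-k}$ or of $e_{-N}$. The relation
$\bar x=\kappa e_Nx$ gives $2k=N$ or $2N=N$, and both are false.

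So $j=N/2$, and by symmetry $N/2$ is also the smallest $\mu$ with $w_\mu\ne0$. For $N/2<\mu<N$ we have
$m_\mu=m'_\mu=0$, and \eqref{coef2} gives $z_\mu=w_\mu=0$. With $\chi=e^{ij(u)}$, we can thus write
$$
z=b\chi+a\chi^2,\qquad z'=b\xi\bar\chi+a'\bar\chi^2,
$$
where $ab\ne0$, $\kappa=\overline{a'}/a$, and $|\xi|=1$ by \eqref{pars}. The case $\mu=j$ of
\eqref{coef2} factors as
$$
(xe_j+a\xi)(\overline{b\xi}-\kappa be_j)=0 .
$$
Hence $x(r)=-a\xi e_{-j}$, and $\bar x=\kappa e_Nx$ gives $a'=a\xi^2$. Putting $\chi'=\xi\bar\chi$, we
obtain $z'=b\chi'+a\chi'^2$ and $x(0)=-a\chi\chi'$, as required. \qed

\end{document}
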